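\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\ACTS}{\curvearrowright}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\title{Tropical Dynamics and a Mirzakhani Recursion over Local Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

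\begin{abstract}
The mapping class group of a bordered surface acts on its $\SL_2$-representations over a non-archimedean local field. For hyperbolic boundary holonomy, we show that this action has a finite Euler characteristic, the invariant that extends covolume to actions that are not proper, and we compute it in every genus. It obeys a recursion of the same shape as Mirzakhani's, and it is a coefficient in the genus expansion of a random matrix model. Markov surfaces are the first examples.

It follows that the domain of discontinuity has finite covolume, with leading term given by Witten--Kontsevich intersection numbers. We also obtain a finiteness theorem for unitary characters with prime power denominators.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a compact connected oriented surface of genus $g$ with $n\geq1$ boundary circles, where $2g-2+n>0$. A \emph{relative character variety} of $\Sigma$ parametrizes the $\SL_2$-characters of $\pi_1\Sigma$ with given boundary traces $t_1,\ldots,t_n$. For $(g,n)=(0,4)$ and $(1,1)$ these varieties are the Markov surfaces
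\[S_{ABCD}\colon X_1^2+X_2^2+X_3^2+X_1X_2X_3=AX_1+BX_2+CX_3+D,\]
and the mapping class group acts through a group commensurable with that of the Vieta involutions.

Jang \cite{Jang} tropicalized this action over a non-archimedean field. When a parameter is not integral, he found a copy of the hyperbolic plane inside the tropical surface, tiled by translates of a bounded ping-pong table. From this he deduced the existence of a Fatou domain and a finiteness theorem for $\Z[\frac1p]$-points. See \cite{CJ} for further $p$-adic dynamics on these surfaces.

Thus a Teichm\"uller space appears in the non-archimedean dynamics, and one wants to know, for every $\Sigma$, how large the corresponding moduli space is. Over $\R$ the answer is Mirzakhani's recursion for Weil--Petersson volumes \cite{Mir}, later identified with the genus expansion of a matrix model \cite{EO,SSS}. Her proof works on a connected component on which the action is proper. Over a local field there is no such component, and proper and recurrent behavior occur together. We show that an exact recursion holds all the same, once both kinds of behavior are counted.

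\subsection{Main Results}
Let $K$ be a non-archimedean local field, with integers $\Oo$, uniformizer $\varpi$, and residue field of order $q$. Put $G=\SL_2(K)$ and
\[P_0=\SL_2(\Oo),\qquad P_1=G\cap\begin{bmatrix}\Oo&\varpi^{-1}\Oo\\ \varpi\Oo&\Oo\end{bmatrix},\qquad I=P_0\cap P_1.\]
Normalize Haar measure by $\vol(I)=1$. For $l\geq1$, consider the compact open set
\[C_l=\big((P_1\setminus I)(P_0\setminus I)\big)^l.\]
An element of $G$ is conjugate into $C_l$ exactly when its trace has absolute value $q^l$.

Choose a point $p_j$ on each boundary circle $\partial_j$, and let $\Pi$ be the fundamental groupoid of $\Sigma$ on these points. It is free, so $\operatorname{Hom}(\Pi,G)\cong G^{2g+2n-2}$. Since $G$ is unimodular, the product Haar measure $\mu$ does not depend on the free basis. It is therefore invariant under the group $\Gamma$ of mapping classes fixing $\partial\Sigma$ pointwise. For positive integers $L=(L_1,\ldots,L_n)$, put $N=\sum L_j$ and
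\[X_L=\{\rho : \rho(\partial_j)\in C_{L_j}\text{ for all }j\},\qquad X_t=\{\rho\in X_L:\tr\rho(\partial_j)=t_j\text{ for all }j\}.\]
Call $L$ \emph{generic} if no sum $\pm L_1\pm\cdots\pm L_n$ vanishes. Then $X_t$, taken modulo the boundary twists, is a compact extension of the set of $K$-points of the relative character variety. It carries the conditional measure $\mu_t$ of \S\ref{sec:measures}.

We measure these actions by their \emph{Euler characteristic} $\chi(\Gamma\ACTS Y)$, defined in \S\ref{sec:euler}. For a free proper action it is the volume of $Y/\Gamma$, and for compact $Y$ it is $\chi(\Gamma)\vol(Y)$. For our spaces, its existence is part of the theorem.

For a parameter $\kappa$, define a kernel on $\Z$ by
\[k(d)=\kappa d\quad(d>0),\qquad k(0)=-1,\qquad k(d)=0\quad(d<0).\]
Define $V_{g,n}(L)=V_{g,n}(L;\kappa)$ by
\begin{equation}\label{eqn:initial}
V_{0,3}=2\kappa,\qquad V_{1,1}(L)=\begin{cases}\frac{\kappa}{24}(L^2-1)&(L\text{ odd}),\\[2pt] \frac{\kappa}{24}(L^2-4)-\frac12&(L\text{ even}),\end{cases}
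\end{equation}
and, for $2g-2+n\geq2$ and $J=\{2,\ldots,n\}$, by
\begin{align}
L_1V_{g,n}(L)={}&\sum_{x,y\geq1}xy\,k(L_1-x-y)\Big[V_{g-1,n+1}(x,y,L_J)\nonumber\\
&\qquad+\sum_{\substack{g_1+g_2=g\\ J_1\sqcup J_2=J}}V_{g_1,|J_1|+1}(x,L_{J_1})V_{g_2,|J_2|+1}(y,L_{J_2})\Big]\label{eqn:recursion}\\
&+\sum_{j\in J}\sum_{x\geq1}x\big[k(L_1+L_j-x)+k(L_1-L_j-x)\nonumber\\
&\qquad\qquad\qquad-k(L_j-L_1-x)\big]V_{g,n-1}(x,L_{J\setminus j}).\nonumber
\end{align}
Terms of negative genus or of type $(0,1)$ or $(0,2)$ are omitted.

\begin{theoremA}\label{thm:A}
Let $\kappa=(q-1)^2/q$.
\begin{enumerate}[(a)]
\item For every $K$ and $L$, the Euler characteristic of $\Gamma\ACTS X_L$ exists, and
\[\chi(\Gamma\ACTS X_L)=q^NL_1\cdots L_n\,V_{g,n}(L;\kappa).\]
\item Let $K$ be a finite extension of $\Q_p$ with $p$ odd, and let $\eta$ be the quadratic character of $\Oo^\times$. If $L$ is generic, then for every $t$ with $|t_j|=q^{L_j}$,
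\[\chi(\Gamma\ACTS X_t)=q^NL_1\cdots L_n\Big[V_{g,n}(L;\kappa)+\eta\big((-\varpi)^Nt_1\cdots t_n\big)V_{g,n}(L;0)\Big].\]
\item Let $a$ be the diagonal $M\times M$ matrix with $M/(q+1)$ entries $q^{1/2}$ and all other entries $-q^{-1/2}$. Let $b$ be a Haar-random unitary conjugate of $a$. Then $L_1\cdots L_nV_{g,n}(L;\kappa)$ is the coefficient of $M^{2-2g-n}$ in the large $M$ expansion of the joint cumulant of $\tr(ab)^{L_1},\ldots,\tr(ab)^{L_n}$.
\end{enumerate}
\end{theoremA}

On each class of $L$ modulo $2$, the function $V_{g,n}$ is a polynomial in the $L_j^2$ (Proposition~\ref{prop:polynomial}). For instance,
\[V_{0,4}=2\kappa^2(L_1^2+L_2^2+L_3^2+L_4^2-1)-12\kappa.\]
This formula and \eqref{eqn:initial} treat the Markov surfaces.

The closest earlier work is that of Magee and Puder \cite{MP}, who expand unitary word integrals in $L^2$-Euler characteristics of stabilizers of maps from surfaces to a bouquet of circles. We borrow their plan: build a contractible complex of arc systems, discard the cells fixed by Dehn twists, and match the others with the Weingarten formula. Their target is a discrete free group. Ours acts on its tree with large stabilizers, and a set of orbits is replaced by a measure space with recurrent dynamics.

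Discrete recursions of Mirzakhani's shape go back to Norbury \cite{Nor} and are known for one-cut matrix models in general \cite{GMM}. What is new in Theorem~\ref{thm:A} is that one of them governs non-archimedean character varieties. For a length identity over local fields, see \cite{HW}.

\subsubsection{Fatou Domains}
A domain of discontinuity is a Fatou domain on which orbits tend to infinity, like the one found in \cite{Jang}. We identify the largest one, up to null sets, and estimate its covolume. A measurable set is \emph{wandering} if its translates are pairwise disjoint.

\begin{theoremA}\label{thm:B}
Let $Y$ be $X_L$, or $X_t$ as in Theorem~\ref{thm:A}(b). There is an invariant open set $\Omega\subset Y$ on which $\Gamma$ acts freely and properly discontinuously, and which contains every wandering set up to a null set. Its covolume is finite. If $(g,n)\neq(0,3)$, then
\[\frac{\vol(\Omega/\Gamma)}{q^NL_1\cdots L_n}=(2\kappa)^{2g-2+n}\int_{\overline{\mathcal M}_{g,n}}\exp\Big(\frac12\sum_jL_j^2\psi_j\Big)+O_{g,n,q}(N^{6g-7+2n}).\]
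\end{theoremA}

The main term has order $N^{6g-6+2n}$, so $\Omega\neq\varnothing$ once $N$ is large. Note that our exact formula concerns the Euler characteristic. For the covolume itself we obtain only this asymptotic, and we do not classify the ergodic components outside $\Omega$.

\subsubsection{Diophantine Questions}
Whang \cite{Wh2} proved finite generation of the nondegenerate $\Z$-points of relative character varieties. Jang \cite{Jang} treated $\Z[\frac1p]$-points on the compact component of $S_{000D}$, for odd $p$ and $0<D<1$. Our arc systems extend the finiteness part of the latter result to all surfaces.

\begin{theoremA}\label{thm:C}
Fix a prime $p$ and boundary traces. Consider the representations $\pi_1\Sigma\to\SU(2)$ with these boundary traces and with all traces in $\Z[\frac1p]$. Apart from finitely many mapping class group orbits of characters, each sends some essential non-peripheral simple closed curve to an element of finite order.
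\end{theoremA}

\subsection{Outline of the Proof, by an Example}
Take the one-holed torus, so that $X_L$ consists of the pairs in $G^2$ with commutator in $C_L$. These lie over the surfaces $S_{000D}$ with $|D|=q^L$. The commutator translates the Bruhat--Tits tree through $2L$ edges. Pulling back the midpoints of edges, as in \cite{CuSh}, gives $L$ disjoint arcs on $\Sigma$. We call such a system a \emph{cut}. It is our tropicalization of the representation.

For $L=3$, there is a cut dividing $\Sigma$ into two hexagons. The representations admitting it have measure $q^2(q-1)^2$, and they admit no other cut. They form a fundamental domain for $\Omega$, which plays the part of Jang's ping-pong table. Its measure equals $3q^3V_{1,1}(3)$.

For $L=2$, every admissible cut misses an essential curve. That curve has elliptic holonomy, and its Dehn twist acts recurrently. However, two disjoint cuts can fill $\Sigma$ together. The representations admitting such a pair have measure $q^2$. A pair is an edge rather than a vertex, so it contributes $-q^2=2q^2V_{1,1}(2)$.

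In general, the cuts of a representation span a contractible complex. Simplices that do not fill $\Sigma$ contribute zero. A filling simplex contributes a product of numbers of closed walks in $\mathbb P^1(\mathbb F_q)$, and the alternating sum of these products is a unitary integral.

\subsection{Structure of the Paper}
Section~\ref{sec:euler} sets up the Euler characteristic. Section~\ref{sec:cuts} introduces cuts, and section~\ref{sec:topology} proves contractibility. Sections~\ref{sec:nonfilling} and \ref{sec:filling} evaluate the two kinds of simplices, and section~\ref{sec:recursion} completes the proof of Theorem~\ref{thm:A}. Sections~\ref{sec:fatou} and \ref{sec:points} prove Theorems~\ref{thm:B} and \ref{thm:C}.

\section{The Euler Characteristic of an Action}\label{sec:euler}

In this section, $\Gamma$ is any countable group. It acts on a second countable, locally compact, totally disconnected space $Y$ and preserves a Radon measure $\nu$. We adapt the Euler characteristic of a group of type FP \cite[Ch.~IX]{Bro}; compare the measured theory of \cite{Gab}.

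\subsection{Definition}
Let $C_c^\infty(Y)$ be the algebra of locally constant, compactly supported complex functions, and let $\Aa=C_c^\infty(Y)\rtimes\Gamma$. For a subgroup $H\leq\Gamma$ and an $H$-invariant open set $Z\subset Y$, we have the $\Aa$-module
\[E(H,Z)=C_c^\infty(\Gamma\times_HZ).\]
Functions on $Y$ act through the map $(\gamma,z)\mapsto\gamma z$. If $Z$ is compact and open, then $E(1,Z)=\Aa1_Z$ is projective. A countable sum $\bigoplus\Aa1_{Z_i}$ is called \emph{free of rank} $\sum\nu(Z_i)$. Thus $E(1,Z)$ is free of rank $\nu(Z)$ for every open $Z$.

\begin{lemma}\label{lem:rank}
Isomorphic free modules have the same rank.
\end{lemma}
\begin{proof}
The formula $\tau(\sum f_\gamma\gamma)=\int f_1\,d\nu$ defines a trace on $\Aa$. For compact open $Z$, it extends to a positive trace on the reduced $C^*$-completion of $1_Z\Aa1_Z$. An idempotent matrix over a $C^*$-algebra is similar to a projection. Hence $\tau$ is a nonnegative additive invariant of finitely generated projective modules.

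If $\bigoplus\Aa1_{Z_i}\cong\bigoplus\Aa1_{Z'_j}$, then each finite partial sum on one side is a direct summand of a finite partial sum on the other. Comparing traces gives both inequalities between the ranks.
\end{proof}

\begin{definition}
If a module $E$ has a finite resolution by free modules of finite rank, let $\chi(E)$ be the alternating sum of their ranks. Put $\chi(\Gamma\ACTS Y)=\chi(C_c^\infty(Y))$.
\end{definition}

By Schanuel's lemma and Lemma~\ref{lem:rank}, this does not depend on the resolution. Iterated mapping cones give \emph{additivity}: if $0\to E_r\to\cdots\to E_0\to E\to0$ is exact and every $\chi(E_i)$ exists, then $\chi(E)$ exists and equals $\sum(-1)^i\chi(E_i)$.

If $Z$ is an open fundamental domain for a free action, then $C_c^\infty(Y)=E(1,Z)$. So $\chi$ is the covolume in that case.

\subsection{Vanishing}
The next lemma is a counterpart of the vanishing theorem of Cheeger and Gromov \cite{CG}.

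\begin{lemma}\label{lem:vanishing}
Let $H\leq\Gamma$ be torsion-free, and let $T\in H$ be central and nontrivial. Suppose that $H/\langle T\rangle$ acts properly and cocompactly on a contractible simplicial complex. Let $Z$ be an $H$-invariant open set such that
\begin{enumerate}[(i)]
\item every compact open subset of $Z$ has a finite $T$-orbit, and
\item almost every point of $Z$ has an infinite $T$-orbit.
\end{enumerate}
Then $\chi(E(H,Z))$ exists and is zero.
\end{lemma}
\begin{proof}
Suppose first that $H=\langle\gamma\rangle$ is cyclic, so that (i) and (ii) hold for $\gamma$. By (i), $Z$ is a countable disjoint union of invariant compact open sets. Each of them has arbitrarily fine finite partitions into compact open pieces permuted by $\gamma$. Select one piece from each cycle. The total measure selected is the integral of the reciprocal of the cycle length, which tends to $0$ under refinement by (ii).

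Hence we can write $E(H,Z)=\bigoplus_iE(\langle\gamma^{n_i}\rangle,Z_i)$, with $Z_i$ compact open and $\sum\nu(Z_i)<\infty$. Multiplication by $\gamma^{n_i}-1$ gives exact sequences
\[0\to E(1,Z_i)\to E(1,Z_i)\to E(\langle\gamma^{n_i}\rangle,Z_i)\to0.\]
Their sum is a free resolution with two terms of equal finite rank.

In general, subdivide the complex so that stabilizers fix their simplices pointwise. Tensor its augmented chain complex with $C_c^\infty(Z)$, and induce to $\Gamma$. This resolves $E(H,Z)$ by finite sums of modules $E(H',Z)$, where $H'$ contains $\langle T\rangle$ with finite index. Each $H'$ is torsion-free and virtually cyclic, hence cyclic. Now apply additivity.
\end{proof}

\section{Tropicalization of Representations}\label{sec:cuts}

We return to the surface $\Sigma$. From now on, $(Y,\nu)$ is either $(X_L,\mu)$, or $(X_t,\mu_t)$ under the hypotheses of Theorem~\ref{thm:A}(b).

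\subsection{The Measures}\label{sec:measures}
If $\rho\in X_L$ preserves a line over $\overline K$, then the boundary eigenvalues on that line have product $1$. So for generic $L$, every $\rho\in X_L$ is absolutely irreducible. In characteristic zero, the boundary traces then form a submersion, by the usual vanishing of $H^2$ at an irreducible representation \cite{Gol}. Hence
\[\mu=\int\mu_t\,dt,\]
where $dt$ is the Haar probability measure on $\{|t_j|=q^{L_j}\}$, and $t\mapsto\mu_t(Z)$ is locally constant for every compact open $Z$. This determines each $\mu_t$ and shows that it is invariant.

\begin{lemma}\label{lem:infinite-order}
Let $c$ be an essential non-peripheral simple closed curve. Then $\rho(c)$ has infinite order for almost every $\rho\in Y$.
\end{lemma}
\begin{proof}
On $X_L$, the equation $\rho(c)^l=1$ is a proper algebraic condition, because $G$ contains nonabelian free groups. For $X_t$, we use that in characteristic zero the relative character variety is integral, and that the traces of non-peripheral multicurves form a basis of its coordinate ring \cite{Wh1}. So $\tr\rho(c)$ is nonconstant, and its level sets in $X_t$ are null. Elements of finite order have only countably many traces.
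\end{proof}

\subsection{Cuts}
Let $\mathcal T$ be the Bruhat--Tits tree \cite{Ser}, with edges of length $1$. The groups $P_0$ and $P_1$ are the stabilizers of adjacent vertices, and $I$ is the stabilizer of the edge $e_0$ between them. The quotient map $h\colon\mathcal T\to\mathcal T/G=[0,1]$ is called the \emph{height}; it sends the vertex of $P_i$ to $i$. The set $C_l$ consists of the elements that translate by $2l$ along an axis running upwards through $e_0$.

A point $\rho\in X_L$ defines a flat bundle over $\Sigma$ with fiber $\mathcal T$, trivialized at each $p_j$. Over $\partial\Sigma$ it has a section $f_\rho$, which starts at the midpoint of $e_0$ over $p_j$ and follows the axis of $\rho(\partial_j)$ at constant speed.

The height $h\circ f_\rho$ does not depend on $\rho$. It divides $\partial\Sigma$ into $N$ \emph{ascending} and $N$ \emph{descending edges}, separated by $N$ minima and $N$ maxima. The section $f_\rho$ assigns an edge of the tree to each of these boundary edges.

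\begin{definition}
A \emph{cut} is a system of $N$ disjoint arcs in $\Sigma$ that match the ascending edges with the descending edges. It is taken up to isotopy, with each endpoint staying inside its edge. A \emph{realization at level $s$} has all endpoints at height $s$.

A cut is \emph{admissible} for $\rho$ if parallel transport along each arc identifies the tree edges at its two ends.

A sequence of cuts $\sigma=(\alpha_1,\ldots,\alpha_r)$ is a \emph{chain} if the cuts have pairwise disjoint realizations at levels $s_1<\cdots<s_r$. Cutting $\Sigma$ along these gives the \emph{faces} of the chain. The chain is \emph{filling} if all its faces are disks.
\end{definition}

The disjoint realization is unique up to isotopy. Since $\Sigma$ is oriented, each arc has a side which is the upper side at both of its ends. In particular, repeating a term of a chain gives a chain.

An admissible arc is never homotopic into $\partial\Sigma$, because an axis does not repeat an edge. Admissibility is an open and closed condition on $\rho$. We write $Y_\sigma$ for the set of $\rho\in Y$ for which all cuts of $\sigma$ are admissible.

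\begin{lemma}\label{lem:order}
\begin{enumerate}[(a)]
\item If $(\alpha,\beta)$ and $(\beta,\alpha)$ are both chains, then $\alpha=\beta$.
\item There is $m_0=m_0(\Sigma,N)$ such that in any chain, $\alpha_i\neq\alpha_{i+1}$ for at most $m_0$ indices $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Lift an ascending edge $e$ to the universal cover. Order all other lifted edges by going once around the boundary of the compactified cover, in the positive direction, starting from $e$. Let $\alpha(e)$ be the edge joined to $e$ by the lift of $\alpha$. These edges, as $e$ varies, determine $\alpha$.

If $(\alpha,\beta)$ is a chain, then the arc of $\beta$ starts later on $e$ than the arc of $\alpha$ and does not cross it. So $\beta(e)\leq\alpha(e)$, which gives (a). It also shows that each change along a chain produces an isotopy class of arcs that has not appeared before. If the edges are shrunk to marked points, these classes belong to one triangulation. Hence their number is bounded.
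\end{proof}

\begin{lemma}\label{lem:level}
Let $F$ be a continuous section over $\Sigma$ extending $f_\rho$, and let $s$ lie in an open interval $U\subset(0,1)$. Some cut has a realization at level $s$ along which $h\circ F\in U$. Every such cut is admissible.
\end{lemma}
\begin{proof}
Approximate $h\circ F$ by a piecewise-linear function that agrees with it on $\partial\Sigma$ and has no vertex at height $s$. The arc components of the level set at $s$ form a cut. Along an arc on which $h\circ F\in(0,1)$, the section $F$ cannot leave an open edge of the tree, so the arc is admissible.
\end{proof}

\section{The Topology of the Cut Complex}\label{sec:topology}

\subsection{The Goal}
Fix $m>m_0$. Let $\Cc(\rho)$ be the simplicial complex whose vertices are the pairs $(i,\alpha)$, with $1\leq i\leq m$ and $\alpha$ admissible for $\rho$. Its simplices are the sets $\{(i_1,\alpha_1),\ldots,(i_r,\alpha_r)\}$ in which $i_1<\cdots<i_r$ and $(\alpha_1,\ldots,\alpha_r)$ is a chain.

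\begin{proposition}\label{prop:contractible}
The complex $\Cc(\rho)$ is contractible for every $\rho\in X_L$.
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:contractible}}
Let $\Ss$ be the space of continuous sections extending $f_\rho$, with the uniform metric. It is nonempty because the fibers are contractible. Fiberwise geodesic interpolation contracts it. We show that the identity of $\Cc(\rho)$ factors through $\Ss$ up to homotopy.

Choose levels $s_1^-<s_1^+<\cdots<s_m^-<s_m^+$, and pairwise disjoint open intervals $U_i^\pm\subset(0,1)$ around them. Say that $F\in\Ss$ \emph{shows} $\alpha$ at $s_i^\pm$ if $\alpha$ has a realization at that level along which $h\circ F\in U_i^\pm$. Cuts shown by $F$ at increasing levels form a chain, since their realizations are disjoint. For a vertex $v=(i,\alpha)$, define the open set
\[\mathcal U_v=\{F\in\Ss: F\text{ shows }\alpha\text{ at both }s_i^-\text{ and }s_i^+\}.\]

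\emph{The sets $\mathcal U_v$ cover $\Ss$.} By Lemma~\ref{lem:level}, $F$ shows an admissible cut $\alpha_i^\pm$ at each $s_i^\pm$. These form a chain. Since $m>m_0$, we have $\alpha_i^-=\alpha_i^+$ for some $i$.

\emph{If several sets $\mathcal U_v$ meet, their vertices span a simplex.} If $F$ lies in both $\mathcal U_{(i,\alpha)}$ and $\mathcal U_{(i,\beta)}$, then $(\alpha,\beta)$ and $(\beta,\alpha)$ are chains, so $\alpha=\beta$. For distinct indices, use the realizations at the levels $s_i^-$.

A locally finite partition of unity therefore gives a map $\Phi\colon\Ss\to\Cc(\rho)$.

Next, give $\Sigma$ a hyperbolic metric with geodesic boundary. For $v=(i,\alpha)$, let $\Ss_v\subset\mathcal U_v$ consist of the sections that are parallel along the geodesic realizations of $\alpha$ at the two levels $s_i^\pm$. For a simplex $\sigma$, put $\Ss_\sigma=\bigcap_{v\in\sigma}\Ss_v$.

The geodesic arcs involved in $\Ss_\sigma$ are pairwise disjoint, because doubling each term of a chain gives a chain. By admissibility, $f_\rho$ extends to a section that is parallel along them, and this extends over $\Sigma$. So $\Ss_\sigma$ is nonempty. It is closed under geodesic interpolation, and hence contractible.

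We use the carrier lemma \cite{Bj}: given contractible subspaces assigned to the simplices of a complex in an inclusion-preserving way, there is a map sending each simplex into its subspace, and any two such maps are homotopic. Apply it to the barycentric subdivision of $\Cc(\rho)$. We obtain $\Psi\colon\Cc(\rho)\to\Ss$ sending each flag $\sigma_0\subset\cdots\subset\sigma_l$ into $\Ss_{\sigma_0}$.

For a point $x$ of this flag, $\Psi(x)$ lies in $\mathcal U_v$ for all $v\in\sigma_0$. So the support of $\Phi\Psi(x)$ spans a simplex together with $\sigma_0$. Thus $\Phi\Psi$ and the identity both send the flag into the closed star of $\sigma_0$, which is contractible. By the carrier lemma they are homotopic. \qed

\section{The Case of Non-filling Chains}\label{sec:nonfilling}

Let $\Gamma_\sigma$ be the stabilizer of a chain $\sigma$. We use the following standard facts \cite{FM,Har}. The group $\Gamma$ is torsion-free, and $\Gamma_\sigma$ is the product of the mapping class groups of the faces, relative to their boundaries. In particular, $\Gamma_\sigma$ is trivial when $\sigma$ fills. Dividing a mapping class group by a boundary twist replaces that boundary circle by a puncture. Every mapping class group of a surface with boundary or punctures acts properly and cocompactly on a contractible complex.

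\begin{proposition}\label{prop:nonfilling}
If $\sigma$ is not filling, then $\chi(E(\Gamma_\sigma,Y_\sigma))=0$.
\end{proposition}
\begin{proof}
We may assume $Y_\sigma\neq\varnothing$. Choose a face that is not a disk, and a curve $c$ inside it parallel to one of its boundary circles. Then $c$ is essential in $\Sigma$.

The boundary circle alternates between arcs and segments of $\partial\Sigma$. Either all these segments contain minima, or all contain maxima, or all lie inside edges. Following $f_\rho$ around the circle shows that $\rho(c)$ fixes a vertex of $\mathcal T$ for each $\rho\in Y_\sigma$. In particular, $c$ is not peripheral.

The Dehn twist $T$ about $c$ is central in $\Gamma_\sigma$. It remains to check (i) and (ii) of Lemma~\ref{lem:vanishing}. For $\delta\in\Pi$ we have
\[\rho(T^l\delta)=\rho(c_1)^{\pm l}\cdots\rho(c_d)^{\pm l}\rho(\delta),\]
where the loops $c_i$ are conjugates of $c$, one for each crossing of $\delta$ with $c$. As $\rho$ ranges over a compact subset of $Y_\sigma$, the elements $\rho(c_i)$ lie in finitely many vertex stabilizers, and these groups are profinite. So $T^{\pm l!}$ tends to the identity uniformly on compact sets, which gives (i).

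Suppose $T^l$ fixes $\rho$, with $l\neq0$. If some $\delta\in\Pi$ crosses $c$ exactly once, then $\rho(c)^l=1$. Otherwise $c$ bounds a subsurface disjoint from $\partial\Sigma$, and $\rho(c)^l$ centralizes the image of its fundamental group. If $\rho(c)^l\neq\pm1$, that image is abelian. Since $c$ is a product of commutators there, $\rho(c)=1$, which is absurd. So $\rho(c)$ has finite order in every case, and Lemma~\ref{lem:infinite-order} gives (ii).
\end{proof}

Call a chain \emph{strict} if consecutive cuts are distinct. Let $w_l$ be the sum of $\nu(Y_\sigma)$ over the $\Gamma$-orbits of strict filling chains of length $l$. The sum over all filling chains of length $r$ is then
\[W(r)=\sum_l\binom{r-1}{l-1}w_l.\]
We will see in \S\ref{sec:filling} that each $w_l$ is finite. So $W$ is a polynomial in $r$ of degree at most $m_0$.

\begin{proposition}\label{prop:euler}
The Euler characteristic of $\Gamma\ACTS Y$ exists and equals $W(0)=\sum_l(-1)^{l-1}w_l$.
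\end{proposition}
\begin{proof}
Let $E_{r-1}$ be the sum of the spaces $C_c^\infty(Y_\sigma)$, over all chains $\sigma$ of length $r$ and all index sets $i_1<\cdots<i_r$ in $\{1,\ldots,m\}$. The simplicial boundary gives a complex of $\Aa$-modules
\[0\to E_{m-1}\to\cdots\to E_0\to C_c^\infty(Y)\to0.\]
It is exact. Indeed, by Proposition~\ref{prop:contractible}, the value of a cycle at $\rho$ bounds a finite simplicial chain of $\Cc(\rho)$. The same one works near $\rho$, and these local choices can be patched along a partition of the support into compact open sets.

Chains of length $r$ have finitely many topological types. So $E_{r-1}$ is a finite sum of modules $E(\Gamma_\sigma,Y_\sigma)$, each orbit of chains occurring $\binom mr$ times. Additivity and Proposition~\ref{prop:nonfilling} give
\[\chi(\Gamma\ACTS Y)=\sum_{r=1}^m(-1)^{r-1}\binom mrW(r).\]
This equals $W(0)$ because $\deg W<m$.
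\end{proof}

\section{The Case of Filling Chains}\label{sec:filling}

\subsection{Permutations}
Number the minima on $\partial\Sigma$ by $1,\ldots,N$, and give each edge the number of its minimum. Let $\zeta\in S_N$ send each minimum to the next one along the boundary, so that $\zeta$ has cycles of lengths $L_j$. A cut defines $\pi\in S_N$, by joining the ascending edge $i$ to the descending edge $\pi(i)$.

Conversely, start from $(\pi_1,\ldots,\pi_r)\in S_N^r$. Attach the corresponding bands to collars of the boundary circles, and cap each inner boundary circle with a disk. The $\Gamma$-orbits of filling chains correspond bijectively to the sequences for which the resulting surface is connected of genus $g$. The faces are of three kinds:
\begin{itemize}
\item \emph{bottom faces}, one with $l$ minima for each $l$-cycle of $\pi_1$;
\item \emph{top faces}, one with $l$ maxima for each $l$-cycle of $\zeta^{-1}\pi_r$;
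\item \emph{middle faces}, one bounded by $2l$ arcs for each $l$-cycle of some $\pi_{i+1}^{-1}\pi_i$.
\end{itemize}
Writing $\#$ for the number of cycles, the surface has Euler characteristic
\begin{equation}\label{eqn:genus}
e(\pi_1,\ldots,\pi_r)=\#\pi_1+\#(\zeta^{-1}\pi_r)-N-\sum_{i<r}\big(N-\#(\pi_{i+1}^{-1}\pi_i)\big).
\end{equation}

The number of closed walks of length $l$ at a given vertex of the complete graph on $q+1$ vertices is
\[m_l(q)=\frac{q^l+(-1)^lq}{q+1}\leq q^{l-1}.\]
Define the \emph{weight} $\wt_q(\sigma)$ as the product of the numbers $m_l(q)$ over the cycles of $\pi_1$ and of $\zeta^{-1}\pi_r$. Note that $m_1(q)=0$. Also, $\wt_1(\sigma)$ is $1$ if all these cycles have even length, and is $0$ otherwise.

\subsection{Fixed Valuations}

\begin{proposition}\label{prop:weight}
If $\sigma$ is filling, then $\mu((X_L)_\sigma)=\wt_q(\sigma)$.
\end{proposition}
\begin{proof}
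Realize $\sigma$ with lowest level $\frac12$, so that each $p_j$ is the ascending end of an arc. Let $\Pi'$ be the fundamental groupoid on the ascending ends of all arcs. Collapsing the arcs shows that $\Pi'$ is generated by the segments into which they divide $\partial\Sigma$, with one relation for each face. Each segment belongs to exactly one face. So omitting one segment from each face gives a free basis.

Let $X'\subset\operatorname{Hom}(\Pi',G)$ be defined by the following conditions on the holonomy of a segment: it lies in $P_0\setminus I$ if the segment contains a minimum, in $P_1\setminus I$ if it contains a maximum, and in $I$ otherwise.

Extending $\rho$ from $\Pi$ to $\Pi'$ means choosing a frame at each new base point. The extension lies in $X'$ exactly when $\rho\in(X_L)_\sigma$ and each frame identifies the tree edge of $f_\rho$ with $e_0$. The frames allowed at one point form a coset of $I$, of volume $1$. So $X'\to(X_L)_\sigma$ pushes Haar measure forward to $\mu$.

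Finally, $X'$ is a product over the faces. A middle face contributes $1$. A bottom or top face with $l$ segments contributes $(1_{P_i\setminus I})^{*l}(1)$. This counts closed walks in the complete graph on $P_i/I$, so it equals $m_l(q)$.
\end{proof}

\subsection{Fixed Traces}

\begin{proposition}\label{prop:twisted}
Under the hypotheses of Theorem~\ref{thm:A}(b), every filling $\sigma$ satisfies
\[\mu_t((X_t)_\sigma)=\wt_q(\sigma)+\eta\big((-\varpi)^Nt_1\cdots t_n\big)\,q^N\wt_1(\sigma)\leq2\wt_q(\sigma).\]
\end{proposition}
\begin{proof}
Both sides are locally constant in $t$, so it suffices to compare Fourier coefficients. For characters $\omega_j$ of $\Oo^\times$, put
\[\Lambda(\omega)=\int_{X'}\prod_j\omega_j\big(\varpi^{L_j}\tr\rho(\partial_j)\big).\]
For $x\in P_1\setminus I$ and $y\in P_0\setminus I$, the matrix $\varpi xy$ is integral, and
\begin{equation}\label{eqn:leading}
\varpi xy\equiv\begin{bmatrix}\varpi x_{12}y_{21}&*\\0&0\end{bmatrix}\pmod\varpi,\qquad\varpi x_{12}y_{21}\in\Oo^\times.
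\end{equation}
So every $x\in C_l$ has $|x_{22}|<|x_{11}|=q^l$. For $z=\operatorname{diag}(u,u^{-1})$ with $u\in\Oo^\times$, it follows that
\begin{equation}\label{eqn:shear}
\tr(zx)=\tr(z^{-1}x^{-1})\in u\tr(x)\big(1+(u-1)\varpi\Oo\big).
\end{equation}

Take an arc joining $\partial_i$ to $\partial_j$. Multiply the holonomy of the segment leaving its ascending end by $z$ on the left. Multiply that of the segment arriving at its descending end by $z^{-1}$ on the right. These two segments are consecutive in the face above the arc, so this operation preserves $X'$ and its measure.

The boundary holonomy lies in $C_{L_i}$ when based at the ascending end, and in $C_{L_j}^{-1}$ when based at the descending end. By \eqref{eqn:shear}, the operation multiplies each of the two traces by $u$, up to $1+(u-1)\varpi\Oo$. If $i=j$, the one trace is multiplied twice.

Put $R_0=\Oo^\times$ and $R_d=1+\varpi^d\Oo$. Let $d\geq1$ be minimal such that all $\omega_j$ are trivial on $R_d$. If $\Lambda(\omega)\neq0$, we conclude that $\omega_i\omega_j=1$ on $R_{d-1}$ for every arc.

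Consider the graph whose vertices are the boundary circles and whose edges are the arcs. It is connected because $\sigma$ fills. It is not bipartite, since counting endpoints would otherwise give $\sum\pm L_j=0$. So the $\omega_j$ agree on $R_{d-1}$ and have order at most $2$ there. For $d\geq2$ this group is pro-$p$ with $p$ odd, which contradicts the minimality of $d$. Hence either all $\omega_j$ are trivial or all equal $\eta$.

In the first case, $\Lambda=\wt_q(\sigma)$. For the second, define
\[\phi(x)=\eta(x_{11})\text{ on }I,\qquad\phi_0(x)=\eta(x_{21})\text{ on }P_0\setminus I,\qquad\phi_1(x)=\eta(\varpi x_{12})\text{ on }P_1\setminus I,\]
all extended by zero. Then $\phi$ is a character of $I$, and $\phi_0,\phi_1$ transform by $\phi$ on both sides. By \eqref{eqn:leading}, the integrand of $\Lambda$ is the product of these functions over all segments. So the integral again factors over the faces, and a middle face contributes $1$.

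We have $\phi_0*\phi_0=\eta(-1)q\,\phi$. Indeed, its value at $1$ is $\eta(-1)q$, and its values on $P_0\setminus I$ are multiples of $\sum_{u\in\mathbb F_q^\times}\eta(u)=0$. The same holds for $\phi_1$, by conjugation with $\left[\begin{smallmatrix}0&1\\ \varpi&0\end{smallmatrix}\right]$. So a bottom or top face with $l$ segments contributes $(\eta(-1)q)^{l/2}$ for even $l$, and $0$ for odd $l$. Therefore $\Lambda=(\eta(-1)q)^N\wt_1(\sigma)$, which proves the formula. The inequality follows from $|\Lambda|\leq\vol(X')$.
\end{proof}

\section{The Recursion}\label{sec:recursion}

In this section $q$ may be any positive integer, including $1$, and we allow all $g\geq0$ and $n\geq1$. Let $W_{g,L}(r)$ be the total weight $\wt_q$ of the sequences in $S_N^r$ whose surface is connected of genus $g$. Repeating a term changes neither the surface nor the weight, and \eqref{eqn:genus} bounds the number of changes. So $W_{g,L}$ is a polynomial in $r$. Put
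\[v_{g,n}(L)=q^{-N}W_{g,L}(0).\]

\subsection{A Unitary Integral}
Let $a,b$ be as in Theorem~\ref{thm:A}(c), and let $u_l=\tr(ab)^l$.

\begin{proposition}\label{prop:cumulant}
For $M\geq N$, the joint cumulant of $u_{L_1},\ldots,u_{L_n}$ is a rational function of $M$. Its expansion at infinity is $\sum_{g\geq0}v_{g,n}(L)M^{2-2g-n}$.
\end{proposition}
\begin{proof}
We use the Weingarten formula \cite{CS} in the following form. By Schur--Weyl duality, $\Ex[b^{\otimes N}]$ is the orthogonal projection of $a^{\otimes N}$ onto the span of the permutation operators. For $M\geq N$ these operators are independent, with Gram matrix $M^N\mathcal G$, where $\mathcal G_{\pi,\pi'}=M^{\#(\pi^{-1}\pi')-N}$.

Let $\tr_\pi$ be the product of $\tr a^l=Mq^{-l/2}m_l(q)$ over the cycles of $\pi$, and put
\[Z(r)=M^{-N}\sum_{\pi,\pi'}\tr_\pi\cdot(\mathcal G^{r-1})_{\pi,\pi'}\cdot\tr_{\zeta^{-1}\pi'}.\]
The product $\prod u_{L_j}$ is the trace of $(ab)^{\otimes N}$ composed with $\zeta^{-1}$. So the projection formula says that $\Ex\prod u_{L_j}=Z(0)$.

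For $r\geq1$, expanding the matrix power and using \eqref{eqn:genus} gives
\[Z(r)=q^{-N}\sum_{\pi_1,\ldots,\pi_r}M^{e(\pi_1,\ldots,\pi_r)}\wt_q(\pi_1,\ldots,\pi_r).\]
Splitting each surface into its components, we obtain
\[Z(r)=q^{-N}\sum_{\mathcal P}\prod_{B\in\mathcal P}\sum_{g\geq0}M^{2-2g-|B|}W_{g,L_B}(r),\]
where $\mathcal P$ runs over the partitions of $\{1,\ldots,n\}$.

Since $\mathcal G=1+O(M^{-1})$, the binomial series shows that every Laurent coefficient of $Z(r)$ is a polynomial in $r\geq0$. Hence the last identity also holds at $r=0$. It is then the relation that defines cumulants from moments.
\end{proof}

\subsection{Integration by Parts}
Put $\varepsilon=q^{1/2}-q^{-1/2}$, so that $\kappa=\varepsilon^2$. The matrices $a$ and $b$ have trace zero and satisfy the Hecke relations
\[a^2=1+\varepsilon a,\qquad b^2=1+\varepsilon b.\]
By induction on $l$, these give
\[\tr((ab)^la)=\tr(b(ab)^l)=\varepsilon(u_1+\cdots+u_l)=:o_l.\]
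Since $ab^2a=1+\varepsilon a+\varepsilon aba$, they also give
\[\tr\big((ab)^l(ba)^{l'}\big)=u_{|l-l'|}+\varepsilon\sum_{i=|l-l'|}^{l+l'-1}o_i,\]
where $u_0=M$. Hence, for $l,l'\geq1$,
\begin{align}
Q_{l,l'}&:=\tr\big((ab)^l(ba)^{l'}\big)-u_{l+l'}\nonumber\\
&=M\delta_{l,l'}+\sum_{x\geq1}\big[k(l+l'-x)-k(|l-l'|-x)\big]u_x.\label{eqn:Q}
\end{align}

Let $D_{ij}$ be the derivation with $D_{ij}a=0$ and $D_{ij}b=[E_{ij},b]$, where $E_{ij}$ is a matrix unit. The law of $b$ is conjugation invariant, so $D_{ij}$ of any polynomial in the entries of $b$ has mean zero. The Leibniz rule gives
\begin{align*}
\sum_{i,j}D_{ij}\big((ab)^l\big)_{ij}&=\sum_{i=1}^l(o_{i-1}o_{l-i}-u_iu_{l-i})=\sum_{x,y\geq1}k(l-x-y)u_xu_y-Mu_l,\\
\sum_{i,j}\big((ab)^l\big)_{ij}D_{ij}u_{l'}&=l'Q_{l,l'}.
\end{align*}
Let $F=\exp(\sum_{j\in J}s_ju_{L_j})$, with formal variables $s_j$. Applying $D_{ij}$ to $((ab)^{L_1})_{ij}F$ and summing, we obtain the Schwinger--Dyson equation
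\[M\,\Ex[u_{L_1}F]=\sum_{x,y\geq1}k(L_1-x-y)\Ex[u_xu_yF]+\sum_{j\in J}s_jL_j\Ex[Q_{L_1,L_j}F].\]
Divide by $\Ex F$, and take the coefficient of $M^{3-2g-n}\prod s_j$. By Proposition~\ref{prop:cumulant} and \eqref{eqn:Q},
\begin{align}
v_{g,n}(L)={}&\sum_{x,y\geq1}k(L_1-x-y)\Big[v_{g-1,n+1}(x,y,L_J)\nonumber\\
&\qquad+\sum_{\substack{g_1+g_2=g\\ J_1\sqcup J_2=J}}v_{g_1,|J_1|+1}(x,L_{J_1})v_{g_2,|J_2|+1}(y,L_{J_2})\Big]\label{eqn:loop}\\
&+\sum_{j\in J}L_j\sum_{x\geq1}\big[k(L_1+L_j-x)-k(|L_1-L_j|-x)\big]v_{g,n-1}(x,L_{J\setminus j}).\nonumber
\end{align}
Here the types $(0,1)$ and $(0,2)$ are included. For $(g,n)=(0,2)$, the right side has the extra term $L_1\delta_{L_1,L_2}$.

\subsection{Proof of Theorem~\ref{thm:A}}
Induction on $L_1$ in \eqref{eqn:loop} gives $v_{0,1}=0$. It follows that $v_{0,2}(x,y)=x\delta_{x,y}$ and
\[v_{1,1}(L)=\sum_{x\geq1}x\,k(L-2x)=L\,V_{1,1}(L).\]
For $v_{0,3}$, we may assume by symmetry that $L_1$ is the largest argument. The terms $k(L_1-L_2-L_3)$ then cancel, leaving
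\[v_{0,3}=L_2L_3\big[k(L_1+L_2-L_3)+k(L_1+L_3-L_2)\big]=2\kappa L_1L_2L_3.\]

For $2g-2+n\geq2$, the terms of \eqref{eqn:loop} containing $v_{0,2}$ add up to
\[2\sum_{j\in J}L_j\sum_{x\geq1}k(L_1-L_j-x)\,v_{g,n-1}(x,L_{J\setminus j}).\]
We have $k(|d|-x)=k(d-x)+k(-d-x)$ for $x\geq1$. So dividing \eqref{eqn:loop} by $L_2\cdots L_n$ turns it into \eqref{eqn:recursion}. We conclude that
\[v_{g,n}(L)=L_1\cdots L_n\,V_{g,n}(L;\kappa).\]
Part (c) is now Proposition~\ref{prop:cumulant}. Part (a) follows from Propositions~\ref{prop:euler} and \ref{prop:weight}. Part (b) follows from Propositions~\ref{prop:euler} and \ref{prop:twisted}, since $q=1$ corresponds to $\kappa=0$. \qed

\subsection{Polynomiality}
Write $V^{\mathrm{Kon}}_{g,n}(L)=\int_{\overline{\mathcal M}_{g,n}}\exp(\frac12\sum L_j^2\psi_j)$. This is a homogeneous polynomial of degree $6g-6+2n$.

\begin{proposition}\label{prop:polynomial}
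On each class of $L$ modulo $2$, the function $V_{g,n}(L;\kappa)$ is a polynomial in the $L_j^2$. Moreover,
\[V_{g,n}(L;\kappa)=(2\kappa)^{2g-2+n}V^{\mathrm{Kon}}_{g,n}(L)+O_{g,n,\kappa}(N^{6g-7+2n}).\]
\end{proposition}
\begin{proof}
Call a sequence $(f(x))_{x\geq1}$ \emph{odd} if it is an odd polynomial on each parity class. Equivalently, $\sum f(x)w^x$ is a rational function that vanishes at $0$, has poles only at $\pm1$, and is invariant under $w\mapsto1/w$. Such functions are closed under products and under multiplication by
\[\sum_dk(d)w^d=-1+\frac{\kappa w}{(1-w)^2}.\]
By induction, the first sum in \eqref{eqn:recursion} is therefore odd in $L_1$. The $j$-th term of the second sum has the form $f(L_1+L_j)+f(L_1-L_j)$, with $f$ odd and extended to $\Z$ by its polynomials. This is odd in $L_1$ and even in $L_j$. The first claim follows.

The Witten--Kontsevich theorem \cite{Kon} may be stated as follows \cite{ABC}. We have $V^{\mathrm{Kon}}_{0,3}=1$ and $V^{\mathrm{Kon}}_{1,1}=L^2/48$, and $V^{\mathrm{Kon}}$ satisfies \eqref{eqn:recursion} with integrals over $x,y>0$ in place of sums and with $\frac12\max\{d,0\}$ in place of $k(d)$. Both the passage from sums to integrals and the value $k(0)=-1$ produce errors of lower degree. So the second claim follows by induction from \eqref{eqn:initial}.
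\end{proof}

\section{Application: Non-archimedean Fatou Domains}\label{sec:fatou}

We prove Theorem~\ref{thm:B}, with
\[\Omega=\{\rho\in Y:\rho\text{ has finitely many admissible cuts, and each is filling}\}.\]

\subsection{Proper and Recurrent Behavior}
Call two cuts \emph{neighbors} if they form a chain in some order. A filling cut has finitely many neighbors. By Proposition~\ref{prop:contractible}, the admissible cuts of any $\rho$ form a nonempty connected graph under this relation.

Let $S$ be the set of admissible cuts of some $\rho\in\Omega$. Near $\rho$, the cuts in $S$ stay admissible, and their finitely many other neighbors stay inadmissible. By connectedness, the set of admissible cuts stays equal to $S$. So $\Omega$ is open, and $\rho\mapsto S$ is locally constant and equivariant.

The torsion-free group $\Gamma$ acts freely on filling cuts, and hence on nonempty finite sets of them. So it acts freely and properly discontinuously on $\Omega$, with an open fundamental domain.

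Let $B\subset Y$ be wandering. Summing over orbits of filling cuts, we have
\begin{equation}\label{eqn:unfold}
\int_B\#\{\text{admissible filling cuts}\}\,d\nu=\sum_{[\alpha]}\sum_{\gamma\in\Gamma}\nu(\gamma B\cap Y_\alpha)\leq\sum_{[\alpha]}\nu(Y_\alpha)=w_1<\infty.
\end{equation}
So almost every point of $B$ has finitely many admissible filling cuts. If $\alpha$ does not fill, the proof of Proposition~\ref{prop:nonfilling} writes $Y_\alpha$ as a countable union of compact sets invariant under a Dehn twist. Hence $\nu(B\cap Y_\alpha)=0$.

Thus $B\subset\Omega$ up to a null set. Taking $B$ to be a fundamental domain in \eqref{eqn:unfold} gives $\vol(\Omega/\Gamma)\leq w_1$.

\subsection{The Covolume}
Call a filling cut \emph{trivalent} if each face is bounded by two or three arcs.

\begin{lemma}\label{lem:trivalent}
If a trivalent cut $\alpha$ is admissible for $\rho$, then it is the only admissible cut.
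\end{lemma}
\begin{proof}
Trivialize the bundle over a face of $\alpha$. Consecutive arcs of the face carry different tree edges. As there are at most three arcs, all carry different tree edges. An arc of an admissible neighbor lies in such a face and has the same tree edge at both ends, so it is parallel to an arc of $\alpha$. Hence $\alpha$ has no admissible neighbor other than itself, and connectedness finishes the proof.
\end{proof}

\begin{lemma}\label{lem:error}
Let $(g,n)\neq(0,3)$. The orbits of strict filling chains, other than single trivalent cuts, have total weight $O_{g,n,q}(q^NL_1\cdots L_nN^{6g-7+2n})$.
\end{lemma}
\begin{proof}
Let $\sigma$ be such a chain, of length $r$ and nonzero weight. Then $\pi_1$ and $\zeta^{-1}\pi_r$ have no fixed points, so they have at most $N$ cycles together. By \eqref{eqn:genus}, we get $r\leq2g-1+n$. By \eqref{eqn:genus} again, they have at least $N+2-2g-n$ cycles together. Hence $\wt_q(\sigma)\leq q^{N+2g-2+n}$, and it remains to count the chains.

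The arcs of $\sigma$ are essential, by Proposition~\ref{prop:weight}. Merge the arcs that are parallel when their ends may slide freely along $\partial\Sigma$. We get a system of $E$ arcs, with boundedly many possible topological types. Some face is bounded by at least four arcs: this holds by assumption if $r=1$, and for a middle face if $r\geq2$. So the system is not maximal, and $E\leq6g-7+3n$.

Given the type and $r$, the orbit of $\sigma$ is determined by the multiplicities of the $E$ arcs and the positions of the points $p_j$ among their ends. There are $O(L_1\cdots L_n)$ choices of positions. The multiplicities satisfy $n$ linear equations, whose matrix is the unsigned incidence matrix of a connected graph on the boundary circles.

If this graph is not bipartite, the rank is $n$, and there are $O(N^{E-n})$ solutions. If it is bipartite, then $n\geq2$, so $2g+n\geq4$. In that case the rank is $n-1$, and every face has at least four arcs, so $E\leq2(2g-2+n)$. There are then $O(N^{4g-3+n})$ solutions. Both exponents are at most $6g-7+2n$.
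\end{proof}

Let $w^*$ be the sum of $\nu(Y_\alpha)$ over the orbits of trivalent cuts. Lemma~\ref{lem:trivalent} gives $w^*\leq\vol(\Omega/\Gamma)\leq w_1$. We also have $\nu(Y_\sigma)\leq2\wt_q(\sigma)$ for every filling chain. So by Proposition~\ref{prop:euler} and Lemma~\ref{lem:error}, both $\vol(\Omega/\Gamma)$ and $\chi(\Gamma\ACTS Y)$ equal
\[w^*+O(q^NL_1\cdots L_nN^{6g-7+2n}).\]
Theorem~\ref{thm:A} and Proposition~\ref{prop:polynomial} now give Theorem~\ref{thm:B}. \qed

\section{Application: Unitary Characters with Prime Power Denominators}\label{sec:points}

We prove Theorem~\ref{thm:C}. Only the existence of a cut is needed, as in the classical transversality argument of \cite{CuSh}.

Let $K$ be the compositum of the quadratic extensions of $\Q_p$. A unitary representation with rational traces spans, over $\Q$, a quaternion algebra or a field of degree at most $2$. So its character is that of some $\rho\colon\pi_1\Sigma\to\SL_2(K)$.

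Define $f_\rho$ as before on the circles with hyperbolic holonomy. On the other circles, let it be constant at a fixed vertex. The number $N$ depends only on the boundary traces. Extend $f_\rho$ to a section $F$, and approximate $h\circ F$ within $\frac14$ as in Lemma~\ref{lem:level}. The level set at $\frac12$ consists of $N$ essential arcs and some closed curves. Along each closed curve $F$ stays inside one edge, so the curve has elliptic holonomy.

If one of these curves is essential and non-peripheral, its trace lies in $\Z_p\cap\Z[\frac1p]\cap[-2,2]=\{0,\pm1,\pm2\}$. It then has finite order in $\SU(2)$.

Otherwise, the closed curves bound disks or boundary annuli disjoint from the arcs, and any loop can be pushed off them without new crossings of the arcs. On each complementary region of the level set, $F$ stays in the open star of one vertex. Crossing an arc moves this vertex to an adjacent one. So a loop $\delta$ meeting the arcs $d$ times has translation length at most $d$, and $|\tr\rho(\delta)|\leq q^{d/2}$.

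Up to mapping classes, there are finitely many systems of $N$ disjoint arcs. A character is determined by the traces of finitely many fixed loops. After applying a mapping class, these traces are elements of $\Z[\frac1p]\cap[-2,2]$ with bounded denominators. This leaves finitely many characters. \qed

\end{document}
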